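\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\Sing}{\operatorname{Sing}}
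\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Torsion homotopy types of smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every $c$-connected finite complex of dimension at most $2^{c-5}$ with finite reduced homology is shown to be homotopy equivalent to a smooth complex affine variety. The same holds for every complex in this range whose rational homotopy type has suitable weights. The varieties are rational and $\A^1$-connected, and for $\A^1$-connected varieties the range is optimal up to a constant factor.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_1,\dotsc,f_k$ be complex polynomials in several variables. Their common zero set has the homotopy type of a finite complex, and every finite simplicial complex occurs: replace each face by its complex affine span. Which homotopy types occur for \emph{smooth} zero sets is an old open problem. Morgan \cite{morgan} showed that the rational homotopy type of a smooth variety carries a weight grading. If all Hodge numbers are of type $(q,q)$, the weights $q$ in degree $n$ lie between $n/2$ and $n$. This condition ignores torsion, and it is empty for a simply connected complex with finite reduced homology. Recent formulations of the problem are \cite[Question 0.1]{hu-wang} and \cite[Problem 5.13]{gkw}. The latter article realizes all finite complexes by Oka manifolds, and asks which ones are realized by algebraically elliptic manifolds.

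Algebraic constructions are available for special homotopy types, such as spheres \cite{adf}, $\PP^1$-suspensions of smooth affine varieties \cite{ado}, and approximations to classifying spaces of finite groups \cite{gkw}. None of them allows arbitrary unstable attaching maps. It is proved here that torsion is no obstruction in a range which grows exponentially with the connectivity. Let $K$ be a $c$-connected finite complex of dimension at most $2^{c-5}$, whose rational homotopy type has weights $n/2<q\leq n-4$ in degree $n$. Then $K$ is homotopy equivalent to a smooth affine variety which is rational, algebraically elliptic, and $\A^1$-connected (Theorem~\ref{thm:main}). In particular, this holds for all complexes in that range with finite reduced homology. For $\A^1$-connected varieties the statement fails in dimension $2^{c+2}$ (Theorem~\ref{thm:sharp}). The problem is not solved in full: larger dimensions and the remaining weights are left open.

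The proof lifts $K$ to a finite motivic cell complex and then makes that complex smooth. After some preliminaries in Section~\ref{sec:prelim}, motivic homotopy classes are represented by morphisms in Section~\ref{sec:param}, which allows cells to be attached to varieties in Section~\ref{sec:cells}. Cells of the wrong weight cannot be attached. Section~\ref{sec:em} shows that suitable motivic Eilenberg-MacLane spaces have no such cells in an exponential range. A Hurewicz theorem in Section~\ref{sec:hurewicz} extracts a finite complex from a tower of these spaces, and Section~\ref{sec:real} assembles the results.

\section{Preliminaries on motivic spaces and slices}
\label{sec:prelim}

The base field is $\CC$, and a \emph{variety} is smooth, connected and affine, unless stated otherwise. Set $S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q}$ and $\pi_{p,q}=[S^{p,q},-]$. A cell $e^{p,q}$ is attached along a map from $S^{p-1,q}$. Morel's theory \cite{morel} is used freely. Complex realization is denoted $r$. It preserves colimits and finite products. Hence it preserves fiber sequences $\cF\to\cE\to\cB$ with connected base, since $\cE$ is then the bar construction on the action of $\Omega\cB$ on $\cF$. It sends $K(\ZZ(q),p)$ to $K(\ZZ,p)$ for $p\geq 2q$ \cite[Section 3.4]{voevodsky}, and thus for $p>q$; likewise for finite coefficients.

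Let $O(S^{p,q})$ be the smallest class of pointed motivic spaces which contains $S^{p,q}\wedge U_+$ for all smooth $U$ and is closed under colimits and cofiber extensions. Its members are $(p-q-1)$-connected. Let $Q=\Omega^\infty\Sigma^\infty$ refer to $\PP^1$-stabilization. The next statement is contained in \cite[Section 3, Proposition 4.2.1, Theorem 1]{abh}; part (3) is the iterated form of Theorem 1 there.

\begin{theorem}[Asok-Bachmann-Hopkins]\label{thm:abh}
Let $q\geq2$, $p\geq q+2$, and $\cX\in O(S^{p,q})$.
\begin{enumerate}
\item The space $\Omega\cX$ is in $O(S^{p-1,q})$. If base and fiber of a fiber sequence are in $O(S^{p,q})$, so is the total space.
\item If $E$ is a very effective spectrum, then $\Omega^\infty\Sigma^{p,q}E\in O(S^{p,q})$.
\item The fiber of $\cX\to Q\cX$ is in $O(S^{a,2q})$, where $a=\min(2p-1,p+2q-1)$.
\end{enumerate}
\end{theorem}

See \cite[Theorem 7.1]{levine} for the following comparison.

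\begin{theorem}[Levine]\label{thm:levine}
If $E$ is an effective torsion motivic spectrum, realization $\pi_{n,0}E\to\pi_n rE$ is bijective for all $n$.
\end{theorem}

A simply connected motivic space is called \emph{torsion} if its homotopy sheaves are. Its suspension spectrum is then torsion. A map of simply connected spaces which is a rational $S^1$-stable equivalence induces isomorphisms on rationalized homotopy sheaves \cite[Section 4.3]{afh}.

Let $\DM$ be the category of effective motives, and $M(\cX)$ the reduced motive of $\cX$. All motives below are bounded below in the homotopy $t$-structure. The effective covers $\f_q$ and the slices $\s_q$ preserve connectivity \cite[Proposition 4]{bachmann}. In particular, the connectivity of $r\f_qM$ tends to infinity with $q$, and $H_\ast(rM)$ is computed by a spectral sequence from the realizations of the slices. For torsion $M$, Theorem~\ref{thm:levine} gives
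\begin{equation}\label{eq:homology}
H_{n,t}(M):=\Hom(\ZZ(t)[n],M)\cong H_n(r\f_tM).
\end{equation}

\begin{definition}
A motive $M$ is \emph{Tate} if $\s_qM\simeq V_q(M)\otimes\ZZ(q)$ for every $q$, where $V_q(M)$ is a perfect complex of abelian groups. A \emph{cell} of $M$ is a pair $(p,q)$ such that $H_p(V_q(M)\otimes\FF_\ell)\neq0$ for some prime $\ell$. Its \emph{dimension} is $p$ and its \emph{weight} is $q$. These terms are applied to spaces via their reduced motives, and also to motives with $\FF_\ell$-coefficients.
\end{definition}

\begin{lemma}\label{lem:classes}
If the Tate motive $M$ has no cell $(n,q)$ with $q>w$, then realization $H^{n,w}(M;\ZZ/\ell)\to H^n(rM;\ZZ/\ell)$ is surjective.
\end{lemma}

\begin{proof}
Realization is bijective for $M/\f_{w+1}M$, which is a finite extension of motives $\ZZ(q)[p]$ with $q\leq w$. The hypothesis implies $H^n(r\f_{w+1}M;\ZZ/\ell)=0$.
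\end{proof}

The following lemma replaces the Serre spectral sequence. Compare the Eilenberg-Moore spectral sequence in \cite[Section 2]{bachmann-hopkins}. It holds with integral or $\FF_\ell$-coefficients.

\begin{lemma}\label{lem:serre}
Let $\cF\to\cE\to\cB$ be a fiber sequence with $\cB\in O(S^{4,2})$ Tate, and let $\Theta$ be the fiber of $M(\cE)/M(\cF)\to M(\cB)$. If one of $\cE,\cF$ is Tate, then $\cE$, $\cF$ and $\Theta$ are Tate. In that case every cell of $\Theta$ is the sum of a cell of $\cB$ and a cell of $\cF$ of smaller weight.
\end{lemma}

\begin{proof}
Set $R=M(\Omega\cB_+)$. The augmentation $R\to\ZZ$ has $1$-effective fiber by Theorem~\ref{thm:abh}. The bar construction identifies the fiber of $M(\cE)\to M(\cB)$ with $M(\cF)\otimes_R\ZZ$, so $\Theta$ is the cofiber of $M(\cF)\to M(\cF)\otimes_R\ZZ$. The $q$-effective motives form a tensor ideal, whence the slice filtration of $M(\cF)$ is one of $R$-modules. For $P=\s_qM(\cF)$, the $R$-linear map $P\to\s_q(P\otimes_R\ZZ)$ is an equivalence. Thus $R$ acts on $P$ through $\ZZ$, and $P\otimes_R\ZZ\simeq P\otimes M(\cB_+)$. It follows that $\Theta$ has a filtration with $q$-effective $q$-th stage and graded pieces $\s_qM(\cF)\otimes M(\cB)$. As $M(\cB)$ is $1$-effective, only the pieces with $q<w$ contribute to $\s_w\Theta$. Induction on $w$ concludes.
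\end{proof}

\section{Elementary properties of parametrized varieties}
\label{sec:param}

\begin{definition}
A variety $X$ is \emph{parametrized} if some morphism $\A^N\to X$ admits a section over a nonempty open subset.
\end{definition}

The aim of this section is to show that parametrized varieties are $\A^1$-naive, a property established for many homogeneous spaces in \cite{ahw}. The argument follows the pattern of Quillen \cite{quillen.patching}, Lindel \cite{lindel} and Vorst \cite{vorst}. Lemma~\ref{lem:local} is close to Banecki's theorem on retract rational varieties \cite{banecki}, and uses Winkelmann's shears \cite{winkelmann}.

Two principles are used throughout. Let $f\in A$ be a nonzerodivisor and $v$ a tuple of variables. \emph{Dilation}: if $\xi(v)\in X(A_f[v])$ and $\xi(0)\in X(A)$, then $\xi(f^Mv)\in X(A[v])$ for $M\gg0$. \emph{Gluing}: if $A_0\to A$ is \'etale, and an isomorphism modulo the nonzerodivisor $f\in A_0$, then $X(A_0)=X(A_{0,f})\times_{X(A_f)}X(A)$, and $A_f=A_{0,f}+f^MA$ for all $M$.

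Let $F$ be one of the functors $A\mapsto X(A)$ and $A\mapsto X(A[t])$ on $\CC$-algebras. An element of $F(A)$ is \emph{polynomial} if it is the image of an element of $F(\CC[u_1,\dotsc,u_N])$ under some homomorphism.

\begin{lemma}\label{lem:local}
Let $\Spec A$ be a variety, and let $\xi\in F(A)$ be polynomial over the fraction field. Then $\xi$ is polynomial on a neighborhood of any finite set $\Sigma$ of closed points.
\end{lemma}

\begin{proof}
Write $\xi=\Phi(a)$ with $\Phi\in F(\CC[u])$ and $a$ a tuple of rational functions. Apply Gabber's presentation lemma \cite[Theorem 3.1.1]{cthk} to a hypersurface containing $\Sigma$ and the poles of $a$. After shrinking around $\Sigma$, it supplies $e,f\in\CC[w_1,\dotsc,w_d]$ without common factor and an \'etale map $\CC[w]_e\to A$ which is an isomorphism modulo $f$, such that $a\in A_f^N$. Choose $M$ such that $\Phi(a+f^Mv)$ is defined over $A[v]$, and write $a=a_0+f^Ma_1$ with $a_0\in\CC[w]_{ef}^N$ and $a_1\in A^N$. By gluing, $\Phi(a_0+f^Mv)$ is defined over $\CC[w]_e[v]$.

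Let $C=\{e=f=0\}\subset\A^d$. Glue $\{f\neq0\}\times\A^N$ and $\{e\neq0\}\times\A^N$ along $u=a_0+f^Mv$. The result is a $\mathbf{G}_a^N$-torsor $E$ over $\A^d\smallsetminus C$. The element $\Phi$ extends to $E$, and $\xi$ is its pullback along a morphism $\Spec A\to E$. It suffices to find $\theta\colon\A^d\to\A^d\smallsetminus C$ which is an isomorphism over a neighborhood of the image $\Sigma'$ of $\Sigma$, because $\theta^\ast E\cong\A^{d+N}$.

Choose general affine coordinates. Since $C$ has codimension at least two, the origin is not in $C$, and for $w\in\Sigma'$ the closure of each line $\{(w_1,\dotsc,w_{i-1},\ast,0,\dotsc,0)\}$ misses the projective closure of $C$. (These are open conditions, and each holds if the origin is $w$ and the axes are general.) Hence there is a polynomial $g_i$, independent of the $i$-th variable, which vanishes on $C$ and on none of these lines. Define $\theta(y)=w$ recursively by $w_i=y_i\,g_i(w_1,\dotsc,w_{i-1},0,\dotsc,0)$. By induction $(w_1,\dotsc,w_i,0,\dotsc,0)\notin C$, and $\theta$ is invertible where these values of the $g_i$ are nonzero.
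\end{proof}

For the rest of this section $X$ is parametrized. Applied to the identity, Lemma~\ref{lem:local} shows that every finite subset of $X$ lies in a \emph{chart}. This means an open set $X_f$ with morphisms $\sigma\colon X_f\to\A^N$ and $\phi\colon\A^N\to X$ such that $\phi\sigma$ is the inclusion. In particular, $X$ is $\A^1$-connected. For $m\gg0$, dilation gives a morphism
\begin{equation}\label{eq:chart}
X\times\A^N\to X,\qquad (x,v)\mapsto\phi\bigl(\sigma(x)+f(x)^mv\bigr).
\end{equation}
It is the identity for $v=0$, and there it is submersive in $v$ if $f(x)\neq0$. Composing finitely many of these shows that $X$ is algebraically elliptic.

\begin{lemma}\label{lem:transport}
Let $I$ be an ideal in the Jacobson radical of $A$, and let $x,y\in X(A)$ be congruent modulo $I$. There is an endomorphism of the $A$-scheme $X_A$ which is the identity modulo $I$ and sends $x$ to $y$.
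\end{lemma}

\begin{proof}
It suffices to treat $A=(1+I)^{-1}\OO(X\times X)$, with $I$ the ideal of the diagonal. Choose charts $X_{f_1},\dotsc,X_{f_k}$ covering $X$, such that $X_{f_j}$ meets every component of $\{f_1=\dotsb=f_{j-1}=0\}$. For $M\gg0$ let $J_j=(f_1(y)^M,\dotsc,f_j(y)^M)$, so that $J_k=A$ and $J_0=0$. Both $A$ and $A/I$ are flat over the Cohen-Macaulay ring $\OO(X)$ via $y$. Hence $f_j(y)$ is a nonzerodivisor modulo $J_{j-1}$, and $I\cap J_{j-1}=IJ_{j-1}$.

Suppose $x'\equiv y$ modulo $IJ_j$, and work modulo $J_{j-1}$. Then $x'\equiv y$ modulo $f_j(y)^MI$, so $f_j(x')$ is a unit multiple of $f_j(y)$. Since $M$ is large, $\sigma_j(y)-\sigma_j(x')=f_j(x')^mb$ with $b\in I^N$. The endomorphism (\ref{eq:chart}) with $v=b$ sends $x'$ to a point congruent to $y$ modulo $I\cap J_{j-1}$. Descending induction on $j$ concludes.
\end{proof}

Call a morphism $s\colon X\times\A^N\times\A^1\to X$ with $s(x,u,0)=x$ a \emph{spray}. A homotopy $h\in X(A[t])$ is \emph{standard} if $h(t)=s(h(0),u,t)$ for some spray $s$ and some $u\in A^N$. Sprays can be composed, and an additional parameter may be used to rescale $t$.

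\begin{lemma}\label{lem:rational}
If $A$ is a localization of a polynomial ring $\CC[u]$, then every $h\in X(A[t])$ is standard.
\end{lemma}

\begin{proof}
Let $R=\OO(X)\otimes A$ with tautological point $x\in X(R)$, and let $I$ be the kernel of the map $R\to A$ given by $h(0)$. Lemma~\ref{lem:transport} provides $g\in1+I$ and an endomorphism $\gamma$ of $X_{R_g}$ with $\gamma\equiv\mathrm{id}$ modulo $I$ and $\gamma(h(0))=x$. By dilation, $G(x,u,t)=\gamma(h(g^Mt))$ is defined over $R[t]$. It satisfies $G(x,u,0)=x$ and $G(h(0),u,t)=h(t)$. Its denominator $e(u)$ is a unit of $A$. A second dilation gives a spray $s(x,u,t)=G(x,u,e^{M'}t)$, and $h(t)=s(h(0),u,e^{-M'}t)$.
\end{proof}

\begin{lemma}\label{lem:field}
Let $L$ be a finitely generated field over $\CC$. There is a localization $B$ of a polynomial ring and a surjection $B\to L$ such that $X(B[t])\to X(L[t])$ is surjective.
\end{lemma}

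\begin{proof}
Write $L=k(\theta)$ with $k$ purely transcendental over $\CC$ and $\theta$ algebraic with minimal polynomial $P$. Set $B=k[y]_{(P)}$ and $B'=L[y]_{(y-\theta)}$. Then $B\to B'$ is \'etale and an isomorphism modulo $P$. Let $\zeta=(y-\theta)^2/P\in PB'$.

Given $h\in X(L[t])$, a chart gives $h=\phi(a)$, with $a$ regular away from the zeros of a monic squarefree $b\in L[t]$. Consider $\Gamma=\{b(t-\zeta)=0\}\subset\Spec B'[t]$. It is finite over $\Spec B[t]$, because $B'=(B\otimes_kL)[\zeta]$ and $t-\zeta$ is algebraic over $k$ on $\Gamma$. It embeds over the closed point of $B$. It also embeds over the generic point, because two conjugates of $\zeta$ differ by a nonconstant function of $y$. Hence $\Gamma$ maps isomorphically onto a divisor $\{\tilde b=0\}\subset\Spec B[t]$.

The preimage of this divisor in $\Spec B'[t]$ is a disjoint union $\Gamma\sqcup\Gamma'$, where the divisor $\Gamma'$ misses $\{P=0\}$. Let $\Spec R$ be the complement of $\Gamma'$. Then $B[t]\to R$ is \'etale and an isomorphism modulo $P\tilde b$. Choose $a_0\in B[t][1/P\tilde b]^N$ congruent to $a(t-\zeta)$ modulo $(P\tilde b)^MR$, with $M\gg0$. By dilation, $\phi(a_0)$ is defined over $R$ and is congruent to $h(t-\zeta)$, hence to $h$, modulo $P$. By gluing it is defined over $B[t]$.
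\end{proof}

\begin{proposition}\label{prop:standard}
If $A$ is a smooth $\CC$-algebra, every $h\in X(A[t])$ is standard.
\end{proposition}

\begin{proof}
Rescaling $t$ by idempotents reduces to the case of a domain. Over the fraction field, $h$ is standard by Lemmas~\ref{lem:rational} and~\ref{lem:field}, and $h(0)$ lies in a chart. Hence $h$ is polynomial there. By Lemma~\ref{lem:local} it is polynomial over $A_{f_i}$ for elements $f_1,\dotsc,f_k$ generating the unit ideal.

Lemma~\ref{lem:rational} now implies that $t\mapsto h(c+t)$ is standard over $A_{f_i}[c]$. If $s$ is a spray, so is $(x,(u,\varphi),t)\mapsto s(x,u/\varphi,\varphi^Mt)$ for $M\gg0$. Clearing denominators in this way gives
\[ h(c+f_i^Mt)=s_i(h(c),u_i(c),t) \]
with $u_i$ defined over $A[c]$. Write $1=\sum a_if_i^M$, and let $c_i$ be the $i$-th partial sum. Then $h(c_it)=s_i(h(c_{i-1}t),u_i(c_{i-1}t),a_it)$. Compose these expressions, taking the $a_i$ and the coefficients of the $u_i(c_{i-1}t)$ as parameters.
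\end{proof}

\begin{theorem}\label{thm:naive}
If $X$ is parametrized and $U$ is a variety, every motivic homotopy class $U\to X$ is represented by a morphism.
\end{theorem}

\begin{proof}
By \cite[Proposition 2.1.3]{ahw} it suffices that $\Sing X\colon A\mapsto X(A[\Delta^\bullet])$ sends the squares occurring in the gluing principle, for smooth $A_0$, to homotopy pullbacks.

Let $T\subset S$ be a closed immersion of smooth affine schemes. Then $\Sing X(S)\to\Sing X(T)$ is a Kan fibration. The claim is that compatible morphisms from $T\times\A^n$ and from the $n$ hyperplanes $S\times\{t_i=0\}$ to $X$ extend to $S\times\A^n$. For $n=1$, apply Proposition~\ref{prop:standard} on $T$ and lift the parameters to $S$. For $n>1$, induction applied to $T\times\A^1\subset S\times\A^1$ gives a morphism $g$ with the correct restrictions, except on $\{t_1=0\}$. Write $g=s(g|_{t_1=0},u,t_1)$, and replace the first argument by the prescribed morphism. The other restrictions do not change. Taking $T=\emptyset$ shows that $\Sing X(S)$ is a Kan complex.

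Consequently, the homotopy pullback attached to $A_0\to A$ and $f$ is the Kan complex $P$ whose $n$-simplices are the $h\in X(A_f[\Delta^n][t])$ with $h(0)$ defined over $A_{0,f}$ and $h(1)$ defined over $A$. Let $P_1\subset P$ consist of those $h$ which are defined over $A$. By gluing, $h\mapsto h(0)$ is a map $P_1\to\Sing X(A_0)$. It is a pullback of the trivial fibration $\Sing X(A[t])\to\Sing X(A)$. It remains to deform a simplex $h$ of $P$ with faces in $P_1$ into $P_1$, keeping the faces in $P_1$.

Write $h=s(h(0),u,t)$. For $M\gg0$, the family $h_v=s(h(0),u+f^Mv,t)$ is defined over $A$ at $t=1$ and on the faces, by dilation. Choose $u_1$ over $A$ such that $u+f^Mu_1$ is defined over $A_{0,f}$. The deformation $v=\lambda u_1$, $\lambda\in\A^1$, leads to a simplex $h'$ defined over $A_{0,f}$. Then $h'(\lambda+(1-\lambda)t)$ deforms $h'$ to the constant homotopy $h'(1)$, which lies in $P_1$.
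\end{proof}

\section{Cell attachments}
\label{sec:cells}

The basic construction is an affine modification in the sense of \cite{kz}. When $X$ is a point, it is a variant of the suspension models in \cite{ado}.

\begin{proposition}\label{prop:modify}
Let $X,D$ be varieties, $\gamma\colon D\times\Gm\to X$ a morphism, and $\iota\colon D\to\A^k$ a closed immersion. After increasing $k$, there is a variety $X'$ with a smooth morphism $t\colon X'\to\A^1$ such that:
\begin{enumerate}
\item $t^{-1}(\Gm)=X\times\A^k\times\Gm$;
\item $(\gamma,\iota,t)$ extends to a closed immersion $D\times\A^1\to X'$;
\item $t^{-1}(0)$ is a vector bundle over $D$ with zero section $D\times0$.
\end{enumerate}
The induced map from the homotopy pushout $(X\times\Gm)\sqcup_{D\times\Gm}D$ to $X'$ has contractible cofiber. If $X$ is rational, parametrized, or has simply connected complex points, the same holds for $X'$.
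\end{proposition}

\begin{proof}
Let $B=\OO(X\times\A^k\times\Gm)$ and $R=\OO(D)$, and let $I$ be the ideal of $D\times\Gm$. Since $K_0(R[t^{\pm1}])=K_0(R)$, after increasing $k$ one has $I/I^2\cong\Lambda[t^{\pm1}]$ for a projective $R$-module $\Lambda$. Let $x$ denote the coordinates of $\A^k$. Choose generators $y_1,\dotsc,y_e$ of $I$ whose classes lie in $\Lambda[t]$ and generate it over $R[t]$. After adding further such elements, $B_0=\CC[t,x,y]$ satisfies $B_0[1/t]=B$. For $M\gg0$ set
\[ B'=\CC[t,x,z_1,\dotsc,z_e],\qquad z_i=y_i/t^M,\qquad X'=\Spec B'. \]
Assertions (1) and (2) are clear.

A power of $t$, independent of $M$, multiplies $I\cap B_0$ into $(y)B_0$. Hence $I\cap B_0\subset tB'$, and $B'/t$ is generated over $R$ by the $z_i$. If $(a_i)$ is one of finitely many generators of the kernel of $B_0^e\to\Lambda[t]$, then a power of $t$ multiplies $\sum a_iy_i$ into $(y)^2B_0$. Hence $\sum a_iz_i\in tB'$. Thus $B'/t$ is a nonzero quotient of the domain $\mathrm{Sym}_R\Lambda$. Both have dimension $\dim B-1$, so they coincide. This proves (3), and smoothness follows by flatness.

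By homotopy purity, the cofiber in question is that of $\PP^1\wedge D_+\to\PP^1\wedge t^{-1}(0)_+$, which is contractible. Rationality is clear. Fix $d\in D$. The group $\pi_1X'(\CC)$ is a quotient of $\pi_1X(\CC)\times\ZZ$ in which the loop $d\times\CC^\times$ dies. Finally, take a chart of $X$ meeting the image of $\gamma(d,-)$, and let $s$ be the morphism (\ref{eq:chart}). For $M'\gg0$,
\[ (v,v',t)\mapsto\bigl(s(\gamma(d,t),t^{M'}v),\ \iota(d)+t^{M'}v',\ t\bigr) \]
is a morphism from an affine space to $X'$ with a rational section.
\end{proof}

\begin{definition}
A \emph{model} of a motivic space $\cX$ is an $S^1$-stable equivalence $\cX\to X$ to a rational parametrized variety with $X(\CC)$ simply connected.
\end{definition}

\begin{lemma}\label{lem:wedge}
Every finite wedge of spheres $S^{p,q}$ with $q+2\leq p\leq2q$ has a model.
\end{lemma}

\begin{proof}
First, for $b<a\leq2b$ there is a variety $D$ with $\Sigma D\simeq S^{a+1,b}$. Let $Y=\{f=0\}\subset\A^n$ be a smooth hypersurface through the origin, and $Y'=\{(y,t):f(ty)/t=1\}\subset\A^{n+1}$. The map $Y'\to\A^n$, $(y,t)\mapsto ty$, pulls $f$ back to $t$ and is an isomorphism over the complement of $Y$. The divisor $\{t=0\}$ is an affine space. Purity gives $\Sigma Y'\simeq\PP^1\wedge Y$. Starting from two points, iteration handles the pairs $(j,j)$ with $j\geq1$. The affine quadric surface handles $(2,1)$. Proposition~\ref{prop:modify} with $X$ a point passes from $(a,b)$ to $(a+2,b+1)$, since the pushout there is the join $D\ast\Gm\simeq\Sigma D\wedge\Gm$.

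The same proposition now gives models $S^{p_i,q_i}\to X_i$ of the individual spheres. Each has a morphism to $\A^1$ with a section, and is a product with an affine space except over one point. Translate this point to $i$, and let $W$ be the fiber product of the $X_i$ over $\A^1$. The sections give maps $X_i\to W$ which agree on $\A^1$, hence a map from the wedge to $W$. By purity, the stable fiber of $W_+\to\A^1_+$ is the sum of one contribution from each special fiber, and that of $X_{i+}\to\A^1_+$ maps isomorphically to the $i$-th one. So the map is a stable equivalence. The other properties follow as in Proposition~\ref{prop:modify}, dilating by a power of $\prod(t-i)$.
\end{proof}

\begin{theorem}\label{thm:model}
Let $\cX$ be obtained from a point by attaching finitely many cells $e^{p,q}$ with $q+3\leq p\leq2q$. Then $\cX$ has a model $X$, and $X(\CC)\simeq r\cX$.
\end{theorem}

\begin{proof}
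It will be shown, by induction on the number of cells of $\cX$, that $\cW\vee\cX$ has a model for every wedge $\cW$ as in Lemma~\ref{lem:wedge}. Let $\cX$ be the cone of $\alpha\colon Z\wedge\Gm\to\cX'$, where $Z=S^{p-2,q-1}$. Set $\cY=\cW\vee\cX'$ and $\cD=\cY\vee Z$. Since $\cW\vee Z$ is again such a wedge, there are models $i\colon\cY\to X$ and $j\colon\cD\to D$. The map $j$ is an isomorphism on cohomology with strictly $\A^1$-invariant coefficients, and $\cD$ is simply connected. Obstruction theory provides a retraction $\rho\colon D\to\cD$.

Let $g\colon\cD\times\Gm\to\cY$ be the projection on $\cY\times\Gm$, and be induced by $\alpha$ on $Z\times\Gm$. By Theorem~\ref{thm:naive}, the class $i\circ g\circ(\rho\times\Gm)$ is represented by a morphism $\gamma\colon D\times\Gm\to X$. Proposition~\ref{prop:modify} gives stable equivalences
\[ (\cY\times\Gm)\sqcup_{\cD\times\Gm}\cD\to(X\times\Gm)\sqcup_{D\times\Gm}D\to X'. \]
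Collapsing $\cY\times\Gm$ to $\cY$ first identifies the source with $\cY\sqcup_{Z\wedge(\Gm)_+}Z$. The pushout $\Gm\sqcup_{(\Gm)_+}S^0$ is contractible, so this is the cone $\cW\vee\cX$ of $\alpha$. The last assertion follows from Whitehead's theorem.
\end{proof}

\section{Slices of motivic Eilenberg-MacLane spaces}
\label{sec:em}

Fix a prime $\ell$ and use $\FF_\ell$-coefficients. The following properties of the symmetric powers $S^n$ of connective motives are taken from \cite[Sections 2.2 and 3.2, Proposition 2.33, Theorems 2.58 and 2.76]{voevodsky}.

\begin{theorem}[Voevodsky]\label{thm:voevodsky}
Let $L=\FF_\ell(q)[p]$ with $p\geq q\geq1$, and let $n=\sum n_i\ell^i$ be the $\ell$-adic expansion.
\begin{enumerate}
\item The reduced motive of $K(\ZZ(q),p)$ is $\bigoplus_{n\geq1}S^nL$.
\item $S^nN$ is a direct summand of $\bigotimes_i\bigl((S^\ell)^{\circ i}N\bigr)^{\otimes n_i}$.
\item For a cofiber sequence $N'\to N\to N''$, the motive $S^nN$ has a finite filtration with graded pieces $S^iN'\otimes S^{n-i}N''$.
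\item If $p\geq2q$, then $S^nL$ is a sum of motives $\FF_\ell(q')[p']$ with $p'\geq2q'$ and $q'\geq q\sum n_i+(\ell-1)\sum in_i$. If $p=2q$ and $n=\ell$, then also $p'\leq2q'+1$.
\end{enumerate}
\end{theorem}

These functors are defined on an unstable category of motives of semi-normal schemes. It contains the connective objects of $\DM$ as a full subcategory, and retracts onto them by restriction to smooth schemes. Part (3) for $N\to0\to N[1]$ shows that
\begin{equation}\label{eq:desusp}
S^nN\text{ is stably an extension of the }S^iN\otimes S^{n-i}(N[1])[-1],\quad0\leq i<n.
\end{equation}
Hence, by induction on $n$ and (3), $S^n$ preserves maps which become invertible after some suspension. An object having a Tate suspension may therefore be replaced by its restriction, which is done tacitly. A Tate motive is \emph{finite} if it lies in the thick subcategory generated by the $\FF_\ell(q)$.

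\begin{lemma}\label{lem:sym}
Let $L=\FF_\ell(q)[p]$ with $q\geq2$ and $p\geq q+2$. Then $S^nL$ is a finite Tate motive, and each of its cells $(p',q')$ satisfies $\ell^{q'}>n$ and $p'\geq p+2n-2$. If $p\leq2q$, then moreover
\begin{enumerate}
\item $p'-q'>p-q$ if $n\geq2$, and
\item $p'\leq2q'$ if $n<\ell^{2q-p+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $p\geq2q$. The split motive $S^nL$ realizes to the reduced chains on the finite complex $\mathrm{SP}^n(S^p)/\mathrm{SP}^{n-1}(S^p)$. That complex is $(p+2n-3)$-connected; see \cite{nakaoka} and \cite[Theorem 1.3]{kallel-karoui}. Together with Theorem~\ref{thm:voevodsky}(4), this gives the first assertions. For $p=2q$ it gives (1), as $p'-q'\geq p'/2\geq q+1$. The case $p<2q$ follows from (\ref{eq:desusp}), by descending induction on $p$ and induction on $n$. Indeed, the terms with $0<i<n$ have cells with
\[ \ell^{q'}\geq(i+1)(n-i+1),\qquad p'\geq2p+2n-4,\qquad p'-q'\geq2(p-q). \]

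For (2), let $\chi(N)$ be the maximum of $p'-2q'$ over the cells of $N$. Let $N$ be a connective finite Tate motive of positive weights. The claim is that
\[ \chi(S^\ell N)\leq\chi(N)+1\qquad\text{if }\chi(N)<0. \]
If $N$ has one cell, this inequality holds for $\chi(N)=0$ by Theorem~\ref{thm:voevodsky}(4). It follows for $\chi(N)<0$ by (\ref{eq:desusp}), because $S^iN$ is a summand of $N^{\otimes i}$ for $i<\ell$. In general, filter $N$ by its cells and apply Theorem~\ref{thm:voevodsky}(3). The mixed terms have $\chi\leq\ell\chi(N)$, which proves the claim. Consequently $\chi((S^\ell)^{\circ i}L)\leq0$ for $i\leq2q-p$, and Theorem~\ref{thm:voevodsky}(2) concludes.
\end{proof}

From now on the coefficients are integral.

\begin{proposition}\label{prop:em}
Let $q\geq2$ and $p\geq q+2$, and let $\ell$ be the least prime dividing $k>1$. Then $K(\ZZ/k(q),p)$ is Tate, and its cells other than $(p,q)$ and $(p+1,q)$ have dimension at least $p+2$. If $p<2q$, then
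\begin{enumerate}
\item every cell $(p',q')\neq(p,q)$ satisfies $p'-q'>p-q$, and
\item every cell with $p'\leq2\ell^{2q-p}+p-2$ satisfies $p'\leq2q'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M$ be the reduced motive of this space. Modulo a prime dividing $k$, all assertions follow from Lemmas~\ref{lem:sym} and~\ref{lem:serre}, applied to
\[ K(\ZZ(q),p)\to K(\ZZ/k(q),p)\to K(\ZZ(q),p+1). \]
For (2), note that a cell of the base with $p'>2q'$ comes from some $S^n$ with $n\geq\ell^{2q-p}$, and so has dimension at least $2\ell^{2q-p}+p-1$. The bound for the fiber is larger.

It remains to see that each slice is killed by a power of $k$, for then it is a retract of a finite extension of its reductions modulo primes dividing $k$. The $k$-th power map of the space is null. On $M$ it induces $k$ plus a map factoring through a finite sum of motives $M^{\otimes i}$ with $i\geq2$. Since $M$ is $1$-effective, $M^{\otimes i}/\f_w(M^{\otimes i})$ depends only on $M/\f_{w-1}M$. By induction on $w$, a power of $k$ kills $M/\f_wM$.
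\end{proof}

\section{Hurewicz maps}
\label{sec:hurewicz}

Morel's Hurewicz theorem concerns the lowest value of $p-q$ among the cells $(p,q)$. For torsion spaces there is a version for the lowest value of $p$. Its proof uses a tower in the manner of \cite[Section 4]{abh}.

\begin{proposition}\label{prop:hurewicz}
Let $\cF\in O(S^{4,2})$ be torsion and Tate, with all cells of dimension at least $n\geq2$. Then $\pi_{j,t}\cF\to H_{j,t}M(\cF)$ is bijective for $0\leq t\leq j\leq n$.
\end{proposition}

\begin{proof}
Both sides vanish if $j-t\leq1$. Proceed by descending induction on $q\geq2$, for spaces $\cF\in O(S^{q+2,q})$.

Let $q\geq n$. Then $r\cF$ is $(n+1)$-connected and $M(\cF)$ is $t$-effective, so the target vanishes by (\ref{eq:homology}). Set $\cF_0=\cF$, and let $\cF_{i+1}$ be the fiber of $\cF_i\to Q\cF_i$. By Theorem~\ref{thm:abh}, $\cF_i$ is a torsion space in $O(S^{q+2+i,q})$. Theorem~\ref{thm:levine} gives $\pi_{j,t}Q\cF_i=0$. Since $\pi_{j,t}\cF_i=0$ for large $i$, the source vanishes too.

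Now let $q<n$, and write $M=M(\cF)$. The zero slice of the sphere is motivic cohomology \cite{voevodsky.zero}, so $\s_q\Sigma^\infty\cF\simeq\s_qM$. This is a finite sum of motives $\ZZ/k(q)[p]$ with $p\geq n$ and $p\geq q+2$. Let $\cB=\Omega^\infty\s_qM$, and let $\cF'$ be the fiber of $\cF\to\cB$. There is a fiber sequence
\[ \mathrm{fib}(\cF\to Q\cF)\to\cF'\to\Omega^\infty\f_{q+1}\Sigma^\infty\cF, \]
whence $\cF'\in O(S^{q+3,q+1})$ by Theorem~\ref{thm:abh}. The space $\cF'$ is torsion, and it is Tate by Proposition~\ref{prop:em} and Lemma~\ref{lem:serre}.

Let $N$ be the cofiber of $M(\cF')\to\f_{q+1}M$. With $\Theta$ as in Lemma~\ref{lem:serre}, there is a cofiber sequence $\Theta\to N\to\f_{q+1}M(\cB)$. The cells of the last term have dimension at least $n+2$, by Proposition~\ref{prop:em}. Suppose the cells of $\cF'$ of weight less than $w$ have dimension at least $n$. Then the cells of $\Theta$ of weight $w$ have dimension at least $2n$, those of $N$ have dimension at least $n+2$, and those of $\cF'$ have dimension at least $n$. So these bounds hold in all weights.

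By (\ref{eq:homology}), $H_{j,t}M(\cF')\to H_{j,t}\f_{q+1}M$ is bijective for $j\leq n$. The induction hypothesis applies to $\cF'$. Compare the long exact sequences of $\cF'\to\cF\to\cB$ and $\f_{q+1}M\to M\to\s_qM$ by the five lemma.
\end{proof}

\begin{corollary}\label{cor:relative}
Let $\cX\to\cK$ be a map of Tate spaces in $O(S^{5,2})$ with torsion fiber. Suppose that the cofiber $C$ of $M(\cX)\to M(\cK)$ has only cells of dimension at least $n\geq3$. Let $\xi\in H_{n,t}(C)$ have order $k$, where $n-t\geq3$. Then the map extends to a space $\cX'=\cX\cup e^{n,t}\cup e^{n+1,t}$, again with torsion fiber, such that $C$ is replaced by the cofiber of a map $\ZZ/k(t)[n]\to C$ extending $\xi$.
\end{corollary}

\begin{proof}
The fiber $\cF$ is in $O(S^{4,2})$ by Theorem~\ref{thm:abh}, and is Tate by Lemma~\ref{lem:serre}. There is a cofiber sequence $\Theta\to M(\cF)[1]\to C$. Induction on the weight shows that the cells of $\cF$ have dimension at least $n-1$, and those of $\Theta$ at least $n+3$. Hence $\pi_{n-1,t}\cF\cong H_{n,t}(C)$ by Proposition~\ref{prop:hurewicz} and (\ref{eq:homology}). So $\xi$ gives a map from the Moore space $S^{n-1,t}\cup_ke^{n,t}$ to $\cF$. Let $\cX'$ be the cone of its composition with $\cF\to\cX$. The map $\cX\to\cX'$ is a rational stable equivalence, so the new fiber is torsion.
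\end{proof}

\section{Realizations}
\label{sec:real}

Let $K$ be a simply connected finite complex. Its minimal Quillen model \cite{quillen.rational} is a free graded Lie algebra on the desuspension of $\tilde H_\ast(K;\QQ)$, with a differential. A \emph{weight grading} on $K$ is a second grading on such a model, induced by a grading of the generators and preserved by the differential. Call it \emph{admissible} if $\tilde H_n(K;\QQ)$ is concentrated in weights $q$ with
\[ n/2<q\leq n-4. \]

\begin{lemma}\label{lem:rationalmodel}
Suppose $K$ has an admissible weight grading. There is a motivic cell complex $\cX_0$, with one cell $e^{p,q}$ for each basis element of $\tilde H_p(K;\QQ)$ of weight $q$, and a rational equivalence $K\to r\cX_0$. For each prime $\ell$, some endomorphism of $\cX_0$ is a rational stable equivalence and is zero on $\tilde H^{\ast,\ast}(\cX_0;\ZZ/\ell)$.
\end{lemma}

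\begin{proof}
Let $v_i$ be the generators of the Quillen model, of degree $p_i-1$ and weight $q_i$, ordered by degree. For a graded rational vector space $E$, let $L(E)$ be the free graded Lie algebra on $\bigoplus_iE^{\otimes q_i}w_i$, where $w_i$ has degree $p_i-q_i-1$. Then $L(E)=\bigoplus_qL_q\otimes_{\Sigma_q}E^{\otimes q}$ for graded $\Sigma_q$-modules $L_q$, and $L(\QQ[1])$ is the free Lie algebra on the $v_i$. A natural differential on $L$ is given by cycles $dw_i\in L_{q_i}$ involving only earlier generators. Choose these inductively to lift the $dv_i$. This is possible because rational coinvariants of a finite group are exact.

Apply Quillen's equivalence to $A\mapsto L(\tilde\QQ[A])$. The result is a functor from finite pointed sets to simply connected rational spaces. It is built by attaching the rationalizations of cells $S^{p_i-q_i}\wedge A^{\wedge q_i}$. Its value on the simplicial circle, formed by geometric realization, has Lie model $L(\QQ[1])$ and so is $K_\QQ$.

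The space of natural maps from $A^{\wedge q}$ to a functor is the total fiber of a split cube of values of that functor. Its homotopy groups therefore commute with rationalization. Multiplying the attaching maps successively by nonzero integers, one obtains a functor $G$ built from the cells $S^{p_i-q_i}\wedge A^{\wedge q_i}$ themselves, with $G(S^1)_\QQ\simeq K_\QQ$.

Extend $G$ to all pointed sets by filtered colimits, apply it sectionwise to $\Gm$, and let $\cX_0$ be the resulting motivic space. Then $r\cX_0\simeq G(S^1)$, since both sides preserve colimits in $G$ and agree naturally on the functors $A\mapsto A^I$. Rationally equivalent simply connected finite complexes with positive weights admit rational equivalences in both directions \cite{bmss}, \cite[Theorem B]{manin}. This gives $K\to r\cX_0$. Finally, the $\ell$-th power map of $\Gm$ induces an endomorphism of $\cX_0$ which preserves the cell filtration and has degree $\ell^q$ on $e^{p,q}$. A suitable iterate has the required properties.
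\end{proof}

\begin{theorem}\label{thm:main}
Let $K$ be a $c$-connected finite complex of dimension at most $2^{c-5}$ with an admissible weight grading. Then $K$ is homotopy equivalent to $X(\CC)$ for a smooth affine variety $X$ which is rational and parametrized. In particular, $X$ is algebraically elliptic and $\A^1$-connected.
\end{theorem}

\begin{proof}
Set $d=2^{c-5}$. One may assume $c\geq9$, since otherwise $K$ is contractible. Take $\cX_0$ from Lemma~\ref{lem:rationalmodel}. The fiber of $K\to r\cX_0$ is $(c-1)$-connected with finite homotopy groups. Refining the Moore-Postnikov tower gives a factorization
\[ K\to P_k\to\dotsb\to P_0=r\cX_0 \]
in which the first map is $(d+3)$-connected. Each $P_i\to P_{i-1}$ is principal with fiber $K(\ZZ/\ell_i,m_i)$, where $\ell_i$ is prime and $c\leq m_1\leq\dotsb\leq m_k$.

\emph{Lifting the tower.} There is a tower of Tate spaces $\cK_i\in O(S^{5,2})$ realizing to the $P_i$, with $\cK_0=\cX_0$, such that every cell $(p,q)$ of $\cK_i$ satisfies:
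\begin{enumerate}
\item[(a)] $p-q\geq3$, with equality only if $i>0$ and $p\leq m_i$;
\item[(b)] $p\leq2q$ if $p\leq d+3$.
\end{enumerate}
Suppose $\cK_{i-1}$ is given, and write $m=m_i$ and $\ell=\ell_i$. By (a) and Lemma~\ref{lem:classes}, the next $k$-invariant lifts to $H^{m+1,m-3}(\cK_{i-1};\ZZ/\ell)$. Let $\cK_i$ be the fiber of the corresponding map to $K(\ZZ/\ell(m-3),m+1)$. It realizes to $P_i$, and fibers over $\cK_{i-1}$ with fiber $K(\ZZ/\ell(m-3),m)$. The cells of this fiber satisfy (a) and (b) by Proposition~\ref{prop:em}, because
\begin{equation}\label{eq:range}
2\ell^{m-6}+m-2\geq d+3.
\end{equation}
Lemma~\ref{lem:serre} and Theorem~\ref{thm:abh} give the claim for $\cK_i$. Set $\cK=\cK_k$.

The obstructions to lifting a map from $\cX_0$ through the tower are reduced motivic cohomology classes with prime coefficients. They vanish after precomposition with the endomorphisms from Lemma~\ref{lem:rationalmodel}. Hence there is a map $\cX_0\to\cK$ with torsion fiber. Let $C$ be the cofiber of $M(\cX_0)\to M(\cK)$. It is a torsion Tate motive. Its cells are cells of $\cK$, or have the form $(p+1,q)$ with $(p,q)$ a cell of $\cX_0$. If $H_nV_t(C)\neq0$, then both $(n,t)$ and $(n+1,t)$ are cells of $C$. So (a), (b) and admissibility imply
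\begin{equation}\label{eq:good}
H_nV_t(C)\neq0\text{ and }n\leq d+2\quad\Longrightarrow\quad t+3\leq n<2t.
\end{equation}

\emph{Attaching Moore spaces.} Start with $\cX=\cX_0$, and let $C$ always denote the cofiber of $M(\cX)\to M(\cK)$. Let $n$ be minimal such that some $H_nV_t(C)$ is nonzero, and suppose $n\leq d$. Take $t$ maximal for this $n$. Then $H_{n,t}(C)\cong H_nV_t(C)$ by (\ref{eq:homology}). Apply Corollary~\ref{cor:relative} to an element of prime order. This replaces the finite group $H_nV_t(C)$ by a proper quotient, and changes no other group $H_jV_q(C)$. In particular, (\ref{eq:good}) persists. After finitely many steps, $C$ has no cells of dimension at most $d$, and $\cX$ has none of dimension greater than $d+1$.

\emph{The top dimension.} The group $H_{d+1}(r\cX)$ is free and rationally zero, hence zero. As $H_{d+2}(P_k)=0$, it follows that $H_{d+2}(rC)=0$. Let $t=\lceil d/2\rceil+1$. By (\ref{eq:good}), the complexes $V_q(C)$ with $q<t$ have no homology in degrees at most $d+2$. Thus
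\[ H_{d+1,t}(C)\cong H_{d+1}(r\f_tC)\cong H_{d+1}(rC). \]
Apply Corollary~\ref{cor:relative} to the generators of a decomposition of this finite group into cyclic summands. Then $H_j(rC)=0$ for all $j\leq d+2$, and $r\cX$ has dimension at most $d+2$. The map $r\cX\to P_k$ therefore lifts to $K$, and the lift is an isomorphism on homology in degrees at most $d+1$. The group $H_{d+2}(r\cX)$ is free and rationally zero. Hence $r\cX\simeq K$.

All cells $e^{p,q}$ of $\cX$ satisfy $q+3\leq p\leq2q$, and Theorem~\ref{thm:model} supplies $X$.
\end{proof}

\begin{corollary}
The conclusion of Theorem~\ref{thm:main} holds in the following cases.
\begin{enumerate}
\item $K$ is $c$-connected with $c\geq6$, its reduced homology is finite, and $\dim K\leq2\ell^{c-5}$, where $\ell$ is the least prime dividing the order of the reduced homology.
\item $K=\Sigma^cK'$ for a connected finite complex $K'$ with $\dim K'+c\leq2^{c-5}$.
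\end{enumerate}
\end{corollary}

\begin{proof}
In the first case, take $\cX_0$ to be a point in the preceding proof. Then $m_i\geq c+1$ and $\ell_i\geq\ell$, so (\ref{eq:range}) holds for $d=\dim K$. In the second case, $c\geq9$ and $K$ is rationally a wedge of spheres $S^n$ with $n\geq10$. Give $S^n$ the weight $\lfloor n/2\rfloor+1$.
\end{proof}

An exponential bound cannot be avoided for varieties of this kind. The argument is the familiar one comparing Milnor operations with coniveau; see for example \cite{benoist-ottem}.

\begin{theorem}\label{thm:sharp}
For $c\geq1$ there is a $c$-connected finite complex of dimension less than $2^{c+2}$, with finite reduced homology, which is not homotopy equivalent to any smooth $\A^1$-connected variety, affine or not.
\end{theorem}

\begin{proof}
Let $n=c+1$ and $N=2^{n+1}-2$. Let $K\to K(\ZZ/2,n)$ be the $N$-th stage of a homology decomposition. Then $K$ has dimension at most $N+1$, and the map is injective on mod $2$ cohomology in degrees at most $N$. Let $x\in H^n(K;\ZZ/2)$ be the fundamental class. The class $Q_0\dotsm Q_{n-1}x$ has degree $N$ and is nonzero. Indeed, this operation sends $x_1\dotsm x_n\in H^n(B(\ZZ/2)^n;\ZZ/2)$ to $\det(x_j^{2^i})_{1\leq i,j\leq n}\neq0$.

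Suppose $K\simeq X(\CC)$ with $X$ smooth and $\A^1$-connected. The unramified cohomology of $X$ vanishes in positive degrees. By the Beilinson-Lichtenbaum theorem, $x$ is the realization of a class $y\in H^{n,n-1}(X;\ZZ/2)$. The motivic Milnor operations realize to the classical ones, and $Q_0\dotsm Q_{n-1}y$ lies in $H^{N,2^n-2}(X;\ZZ/2)$. This group vanishes since $N>2(2^n-2)$, a contradiction.
\end{proof}

Consider the largest $d$ such that all $c$-connected complexes of dimension at most $d$ with finite reduced homology are realized by smooth $\A^1$-connected varieties. For $c\geq6$ it thus lies between $2^{c-4}$ and $2^{c+2}$. Whether the complexes in Theorem~\ref{thm:sharp} are realized by other smooth varieties remains open.

\end{document}
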